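\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
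\DeclareMathOperator{\df}{def}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Elliptic measures and uniform rectifiability]{Elliptic measures characterize uniform rectifiability in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma\subset\R^n$ be Ahlfors regular of dimension $d<n-1$, and let $D$ be the regularized distance to $\Gamma$ of David, Feneuil and Mayboroda. Call an operator $-\dv(D^{d+1-n}\A\nabla)$ natural if the elliptic matrix $\A$ is a smooth function of finitely many of the scale invariant derivatives $\nabla D, D\nabla^2D,\dots$. We prove that $\Gamma$ is uniformly rectifiable if and only if the elliptic measure of every natural operator is $A_\infty$ with respect to the Hausdorff measure. The dimension $d$ is not assumed to be an integer.

In the free boundary direction, it is enough to test finitely many scalar operators, which are fixed in advance and are as close as we like to the standard one. Almost surely, it is also enough to test a single random operator, and the absolutely continuous part of its elliptic measure is rectifiable.
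\end{abstract}

\maketitle

\noindent{\bf Key words.} elliptic measures, $A_\infty$-absolute continuity, uniform rectifiability, degenerate operators, free boundary problems.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is about the free boundary problem for elliptic measure on sets of dimension $d<n-1$ in $\R^n$. We ask whether the uniform rectifiability of such a set can be read off from the quantitative absolute continuity of its elliptic measures. We show that it can, provided that one tests several operators, or one operator drawn at random. We begin with the background; the theorems are in Section \ref{sec.results}.

\subsection{A brief review of the codimension one case}
Dahlberg \cite{dah} proved that the harmonic measure of a Lipschitz domain is $A_\infty$ with respect to the surface measure. For a uniform domain with $(n-1)$-Ahlfors regular boundary, this property is equivalent to the uniform rectifiability of the boundary \cite{hm,hmu}, and the same holds for Dahlberg-Kenig-Pipher operators \cite{hmmtz}. There is also a qualitative version: where harmonic measure is absolutely continuous with respect to $\mathcal H^{n-1}$, on a set of finite $\mathcal H^{n-1}$ measure, it is rectifiable \cite{seven}.

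\subsection{History of the problem in higher codimension}

\subsubsection{The operators}
Throughout the paper we fix $n\ge2$, a real number $d\in(0,n-1)$, and constants $\beta>0$ and $C_0\geq1$. Let $\cR$ be the class of non-zero Borel measures $\sigma$ on $\R^n$ such that
\[
C_0^{-1}r^d\le\sigma(B(x,r))\le C_0r^d\qquad\text{for }x\in\Gamma:=\supp\sigma,\ r>0.
\]
We write $\Omega=\R^n\setminus\Gamma$, $\delta=\dist(\cdot,\Gamma)$ and $\Delta(x,r)=B(x,r)\cap\Gamma$. Sets of dimension at most $n-2$ are invisible to the Laplacian. David, Feneuil and Mayboroda \cite{dfm1} therefore built an elliptic theory, including elliptic measures $\omega_L=\{\omega_L^X\}_{X\in\Omega}$, for operators whose coefficients have size $\delta^{d+1-n}$. Their substitute for the Laplacian \cite{dfm2} is
\begin{equation}\label{eq.Lbeta}
L_\beta=-\dv(D^{d+1-n}\nabla),\qquad D(X)=D_\beta(X)=\Big(\int_\Gamma|X-y|^{-d-\beta}\,d\sigma(y)\Big)^{-1/\beta}.
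\end{equation}
As usual, $\omega_L\in A_\infty(\sigma)$ means that for each $\eps>0$ there is $\eta>0$ such that $\omega^X_L(E)<\eta\,\omega^X_L(\Delta)$ implies $\sigma(E)<\eps\,\sigma(\Delta)$, for all Borel sets $E\subset\Delta=\Delta(x,r)$ and all $X\in\Omega\setminus B(x,2r)$.

\subsubsection{From rectifiability to absolute continuity}
David and Mayboroda \cite{dm1} and Feneuil \cite{fen1} proved that $\omega_{L_\beta}\in A_\infty(\sigma)$ if $\Gamma$ is uniformly rectifiable. By the work of Feneuil and Poggi \cite{fp}, this remains true after additive, scalar-multiplicative and antisymmetric Carleson perturbations. These results do not allow the coefficients to depend on the direction from which $\Gamma$ is approached. For instance, when $\Gamma=\R^d\times\{0\}$, the multiplier $\exp(\partial_nD)$ oscillates by a fixed amount at every location and scale. For flat boundaries, such coefficients are treated in \cite{fen2}.

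\begin{question}\label{q1}
Does the $A_\infty$ property hold on uniformly rectifiable sets for operators that depend on the direction?
\end{question}

\subsubsection{From absolute continuity to rectifiability}
A principal aim of the theory has been a converse. David, Engelstein and Mayboroda \cite{dem} found an obstruction: if $\beta=n-d-2>0$, then $L_\beta D_\beta=0$, and $\omega_{L_\beta}\in A_\infty(\sigma)$ for \emph{every} $\sigma\in\cR$. In \cite{dm1,dfm3} this ``magic'' case is expected to be an accident, and \cite{dfm3} observes that the codimension one methods do not seem to adapt. The characterizations obtained in \cite{dm2,fl} use the shape of the Green function inside $\Omega$ in place of the elliptic measure.

\begin{question}\label{q2}
Is there a characterization of uniform rectifiability, for $d<n-1$, by the $A_\infty$ property of elliptic measures?
\end{question}

\begin{question}\label{q3}
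On an unrectifiable set, is absolute continuity of the elliptic measure an exceptional property of the operator?
\end{question}

\subsection{Main results}\label{sec.results}
We consider the operators whose coefficients are local expressions in $D$ that respect translations and dilations. Put
\[
J_kD=(\nabla D,\ D\nabla^2D,\ \dots,\ D^{k-1}\nabla^kD),
\]
and let $JD$ be the corresponding infinite sequence. Each entry of $JD$ is bounded on $\Omega$, uniformly for $\sigma\in\cR$.

\begin{definition}[Natural operators]
An operator is \emph{natural} if it has the form
\[
L=-\dv\big(D^{d+1-n}F(J_kD)\nabla\big),
\]
where $k\ge1$ and $F$ is a smooth function with values in the real $n\times n$ matrices, not necessarily symmetric, such that $F\xi\cdot\xi>0$ for $\xi\neq0$.
\end{definition}

We also use a family with no derivatives in it. A \emph{gauge} is a continuous function $p$ on $\R^n$, positive away from $0$, with $p(\lambda X)=\lambda p(X)$ for $\lambda>0$. For $s>0$ and a gauge $p$ that is smooth away from $0$, set
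\begin{equation}\label{eq.Lsp}
D_{s,p}(X)=\Big(\int_\Gamma p(X-y)^{-d-s}d\sigma(y)\Big)^{-1/s},\qquad L_{s,p}=-\dv\big((D_s+D_{s,p})^{d+1-n}\nabla\big).
\end{equation}
Anisotropic distances of this kind were studied by Engelstein, Jeznach and Mayboroda \cite{ejm}. Our first theorem answers Question \ref{q1}.

\begin{theorem}[Dahlberg's theorem for natural operators]\label{Main1}
Let $\sigma\in\cR$. If $d$ is an integer and $\Gamma$ is uniformly rectifiable, then $\omega_L\in A_\infty(\sigma)$ for every natural operator $L$, and for every $L=L_{s,p}$.
\end{theorem}

The second theorem is our main result. It answers Question \ref{q2}.

\begin{theorem}[$A_\infty$ characterizes uniform rectifiability]\label{Main2}
Let $\eps>0$. There are finitely many polynomials $q_1,\dots,q_N$ in the entries of $JD$, depending only on $n,d,\beta,C_0,\eps$, such that for every $\sigma\in\cR$ we have $|q_l(JD)|\le\eps$ on $\Omega$, and the following are equivalent.
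\begin{enumerate}[(i)]
\item $d$ is an integer and $\Gamma$ is uniformly rectifiable.
\item $\omega_L\in A_\infty(\sigma)$ for every natural operator $L$.
\item $\omega_L\in A_\infty(\sigma)$ for the $N$ scalar operators $L=-\dv(e^{q_l(JD)}D^{d+1-n}\nabla)$.
\item $\omega_L\in A_\infty(\sigma)$ for every operator $L=L_{s,p}$.
\end{enumerate}
\end{theorem}

Every $\beta>0$ is allowed, including the magic one. Theorem \ref{Main2} is an analogue, for elliptic measure, of the theorem of David and Semmes \cite{ds1} that uniform rectifiability is equivalent to the $L^2$ boundedness of all singular integrals with smooth odd kernels.

For Question \ref{q3}, let $h_1,h_2,\dots$ be the list of all monomials in the entries of $JD$, including the constant $1$. We fix numbers $c_i>0$ that decrease fast enough, depending only on $n,d,\beta,C_0$ and the list (see Sections \ref{sec.rules} and \ref{sec.flat}). Let $\PP$ be the uniform product probability on $[-1,1]^\N$, and for $t\in[-1,1]^\N$ set
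\begin{equation}\label{eq.Lt}
L^t=-\dv(a^t\nabla),\qquad a^t=D^{d+1-n}\exp\Big(\sum_it_ic_ih_i\Big).
\end{equation}

\begin{theorem}[One random operator detects rectifiability]\label{Main3}
Let $\sigma\in\cR$.
\begin{enumerate}[(a)]
\item If $d$ is an integer and $\Gamma$ is uniformly rectifiable, then $\omega_{L^t}\in A_\infty(\sigma)$ for every $t$.
\item Otherwise, $\omega_{L^t}\notin A_\infty(\sigma)$ for almost every $t$.
\item For almost every $t$, the part of $\omega^X_{L^t}$ that is absolutely continuous with respect to $\sigma$ is carried by a $d$-rectifiable set if $d$ is an integer, and is zero if $d$ is not an integer.
\end{enumerate}
\end{theorem}

Let us state the limits of these results. The number $N$ comes from compactness and is not explicit. The null set in Theorem \ref{Main3} depends on $\sigma$. We claim no converse for any one prescribed operator, such as $L_\beta$; the magic case shows that a converse cannot hold for each natural operator separately.

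We now describe the proofs. Say that an operator is \emph{balanced} if its elliptic measure with pole at infinity is exactly a multiple of $\sigma$. A compactness argument, in the tradition of \cite{kt,dm2}, reduces the converse to showing that only flat measures are balanced for all our operators. To prove this, we differentiate with respect to a scalar multiplier, which is the kind of perturbation singled out in \cite{fp}. If $G$ is the Green function with pole at infinity and $v$ is a rapidly decaying solution, we find that $\nabla G\cdot\nabla v$ is orthogonal to all functions of $JD$. By analyticity, $JD$ separates points up to the symmetries of $\Gamma$. So, once $v$ is averaged over these symmetries, $\nabla G\cdot\nabla v$ vanishes identically. Then \emph{the product $Gv$ is again a solution}, and the comparison principle forces $\Gamma$ to be a plane.

For Theorem \ref{Main1} we start from the method of Feneuil \cite{fen1}, who compares the flux of $D$ with an explicit divergence free field. Here the two differ at leading order. We correct $D$ by solving a Fokker-Planck equation on the normal spheres, and we correct the field with antisymmetric potentials. In codimension two a vortex remains, which needs its own argument.

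Section \ref{S2} recalls the elliptic theory, and Section \ref{S3} relates $A_\infty$ to balanced operators. Theorem \ref{Main1} is proved in Section \ref{S4}. Section \ref{S5} contains the rigidity argument, and Section \ref{S6} the proofs of Theorems \ref{Main2} and \ref{Main3}.

\subsection{Applications of main results}
The first one is a higher codimension counterpart of the characterization in \cite{hmm,gmt}.

\begin{corollary}[Carleson measure estimates characterize uniform rectifiability]
Let $\sigma\in\cR$. Then $d$ is an integer and $\Gamma$ is uniformly rectifiable if and only if, for each natural operator $L$, there is $C$ such that all bounded solutions of $Lu=0$ in $\Omega$ satisfy
\begin{equation}\label{eq.cme}
\int_{B(x,r)}|\nabla u|^2\delta^{d+2-n}\,dX\le C\|u\|_\infty^2\,r^d\qquad\text{for }x\in\Gamma,\ r>0.
\end{equation}
\end{corollary}

\begin{proof}
Section \ref{S4} proves \eqref{eq.cme} on uniformly rectifiable sets. Conversely, \eqref{eq.cme} implies $\omega_L\in A_\infty(\sigma)$ by Lemma \ref{lm.cme}, and Theorem \ref{Main2} applies.
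\end{proof}

The second one compares elliptic measures only with each other, as in \cite{fp}.

\begin{corollary}[Instability of the magic case]
Let $d<n-2$, $\beta=n-d-2$ and $\sigma\in\cR$. Then $\omega_L\in A_\infty(\omega_{L_\beta})$ for all natural $L$ if and only if $d$ is an integer and $\Gamma$ is uniformly rectifiable.
\end{corollary}

\begin{proof}
We have $\omega_{L_\beta}\in A_\infty(\sigma)$ by \cite{dem}, and $A_\infty$ is an equivalence relation. Now use Theorem \ref{Main2}.
\end{proof}

\section{Hypotheses and elliptic theory}\label{S2}

We write $m=n-d$ and $w=\delta^{1-m}$. Integrals with no measure indicated are Lebesgue integrals. The symbols $\Gamma,\Omega,\delta,D$ refer to the measure under discussion, and carry an index when there are several. A measure is \emph{flat} if it is a positive multiple of $\mathcal H^d|_P$ for a $d$-plane $P$. There are no flat measures when $d\notin\N$.

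\subsection{Geometry}
Let $\mu\in\cR$. Since $d<n-1$, the domain $\Omega$ has Corkscrew points and Harnack chains \cite{dfm1}. We denote by $X_{x,r}$ a Corkscrew point, so that $X_{x,r}\in B(x,r)$ and $\delta(X_{x,r})\approx r$. A covering argument gives
\begin{equation}\label{eq.w}
\int_{B(x,r)\cap\{\delta<s\}}w\lesssim s\,r^d\qquad\text{for }x\in\Gamma,\ 0<s\le r.
\end{equation}
The function $D$ is real analytic in $\Omega$, with $D\approx\delta$ and $|\nabla^jD|\le C_j\delta^{1-j}$. We set $D=0$ on $\Gamma$.

The class $\cR_0=\{\mu\in\cR:0\in\Gamma_\mu\}$ is compact and metrizable for weak convergence. If $\mu_j\to\mu$ in $\cR$, then $\delta_{\mu_j}\to\delta_\mu$ locally uniformly, and $D_{\mu_j}\to D_\mu$ in $C^\infty_{\rm loc}(\Omega_\mu)$.

A \emph{homothety} is a map $g(X)=\lambda_gX+b$ with $\lambda_g>0$; translations are included. It acts on $\cR$ by $g\cdot\mu=\lambda_g^d\,g_\#\mu$, and
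\[
D_{g\cdot\mu}\circ g=\lambda_gD_\mu,\qquad (JD_{g\cdot\mu})\circ g=JD_\mu.
\]
For $x\in\Gamma$ and $r>0$ we write $\sigma_{x,r}\in\cR_0$ for $g\cdot\sigma$, where $g(X)=(X-x)/r$.

\subsection{Elliptic theory}
We first recall the criterion that we use for $A_\infty$.

\begin{lemma}[Carleson estimates imply $A_\infty$, {\cite[Theorem 8.9]{dfm2}, \cite[Theorem 1.22]{fp}}]\label{lm.cme}
Let $L=-\dv(w\A\nabla)$, with $\A$ bounded and uniformly elliptic. If \eqref{eq.cme} holds for all bounded solutions, then $\omega_L\in A_\infty(\sigma)$.
\end{lemma}

For the converse, scalar operators are enough. A \emph{conductivity} for $\mu$ is a locally Lipschitz function $a$ on $\Omega$ with $a\approx w$ and $\delta|\nabla a|\lesssim w$. Solutions of $\dv(a\nabla u)=0$ satisfy
\begin{equation}\label{eq.grad}
\delta(X)|\nabla u(X)|\lesssim\sup_{B(X,\delta(X)/2)}|u|.
\end{equation}
We say that $u$ \emph{vanishes on $\Gamma$} in a ball $B$ if $u$ is continuous in $B$, $u=0$ on $\Gamma\cap B$, and $|\nabla u|^2w\in L^1_{\rm loc}(B)$. Compactly supported functions that vanish on $\Gamma$ are valid test functions. Solutions that vanish on $\Gamma$ satisfy the boundary Caccioppoli and H\"older estimates and, if they are positive, the Carleson estimate $\sup_{B(x,r)}u\lesssim u(X_{x,r})$. These facts and the following ones are in \cite[Sections 8--11]{dfm1}, \cite[Section 6]{dem} and \cite[Section 2]{dm2}. The constants depend only on $n,d,C_0$ and the bounds on $a$.

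\begin{enumerate}[(E1)]
\item\label{E1} {\bf Dirichlet problem.} For $\vp\in C_c^\infty(\R^n)$, the function $v_\vp(X)=\int\vp\,d\omega^X$ is a bounded solution, and $v_\vp-\vp$ vanishes on $\Gamma$.
\item\label{E2} {\bf Comparison principle.} There are $K\geq 2$ and $\kappa>0$ such that, if $u_1,u_2$ are positive solutions in $B(x,Kr)\cap\Omega$ that vanish on $\Gamma$, with $x\in\Gamma$, and $f=u_1/u_2$, then $f\approx f(X_{x,r})$ on $B(x,r)\cap\Omega$, and $\osc_{B(x,s)\cap\Omega}f\lesssim(s/r)^\kappa f(X_{x,r})$ for $s\le r$.
\item\label{E3} {\bf Green function.} The Green function $\mathcal G(X,Y)$ is symmetric. Away from $X$, the function $\mathcal G(X,\cdot)$ is a positive solution that vanishes on $\Gamma$. We have $\mathcal G(X,Y)\approx|X-Y|^{1-d}$ if $\delta(X)\approx\delta(Y)\approx|X-Y|$, and $v_\vp(X)=-\int a\nabla\vp\cdot\nabla\mathcal G(X,\cdot)$ if $X\notin\supp\vp$.
\item\label{E4} {\bf Pole at infinity.} Up to a constant factor, there is exactly one positive solution $G$ in $\Omega$ that vanishes on $\Gamma$. There is a doubling measure $\omega^\infty$ on $\Gamma$ with
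\begin{equation}\label{eq.riesz}
\int a\nabla G\cdot\nabla\vp=-\int\vp\,d\omega^\infty\qquad\text{for }\vp\in C_c^\infty(\R^n).
\end{equation}
For $E\subset\Delta=\Delta(x,r)$ and $X\in\Omega\setminus B(x,2r)$,
\[
\omega^\infty(\Delta)\approx r^{d-1}G(X_{x,r}),\qquad\frac{\omega^\infty(E)}{\omega^\infty(\Delta)}\approx\frac{\omega^X(E)}{\omega^X(\Delta)}.
\]
\end{enumerate}

The next lemma is of a standard type, see \cite[Section 2]{dm2}.

\begin{lemma}[Continuity]\label{lm.cont}
Let $\mu_j\to\mu$ in $\cR$. Let $a_j$ be conductivities for $\mu_j$, with uniform bounds, that converge to $a$ locally uniformly in $\Omega_\mu$. Normalize $G_j(X_0)=G(X_0)=1$ at some $X_0\in\Omega_\mu$. Then $G_j\to G$ locally uniformly and $\omega_j^\infty\to\omega^\infty$ weakly.
\end{lemma}

\begin{proof}
On each ball, the $G_j$ are uniformly bounded and equicontinuous, and have uniformly bounded energy. Any subsequential limit is a positive solution for $a$ that vanishes on $\Gamma_\mu$, so it equals $G$. Moreover, $\nabla G_j\to\nabla G$ weakly in $L^2_{\rm loc}(\Omega_\mu)$. By \eqref{eq.w} and the Cauchy-Schwarz inequality, the region $\{\delta_\mu<\eta\}$ contributes $O(\eta^{1/2})$ to the left-hand side of \eqref{eq.riesz} for all large $j$. Hence we may pass to the limit in \eqref{eq.riesz}.
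\end{proof}

\section{$A_\infty$-weights and balanced operators}\label{S3}

\subsection{Rules and their defect}\label{sec.rules}

\begin{definition}[Balanced conductivities]
A conductivity $a$ for $\mu$ is \emph{balanced} if $\omega^\infty$ is a constant multiple of $\mu$. We then normalize $G$ so that $\omega^\infty=\mu$.
\end{definition}

By \ref{E4} and \eqref{eq.grad}, a balanced conductivity satisfies
\begin{equation}\label{eq.Gdelta}
G\approx\delta\qquad\text{and}\qquad|\nabla G|\lesssim1.
\end{equation}

\begin{definition}[Rules]
A \emph{rule} assigns to each $\mu\in\cR$ a conductivity $a_\mu$, with uniform bounds, in such a way that $a_{g\cdot\mu}\circ g=\lambda_g^{1-m}a_\mu$ for every homothety $g$, and $a_{\mu_j}\to a_\mu$ locally uniformly in $\Omega_\mu$ when $\mu_j\to\mu$.
\end{definition}

The coefficients of the scalar natural operators and of $L_{s,p}$ are rules. We require that $c_i(|h_i|+\delta|\nabla h_i|)\le2^{-i}$ on $\Omega_\mu$ for all $\mu\in\cR$. Then the $a^t$ are rules as well, with bounds independent of $t$.

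Fix $\zeta_0\in C_c^\infty(\R^n)$ with $\zeta_0\ge\mathbf 1_{B(0,1)}$, and a sequence $\zeta_1,\zeta_2,\ldots\in C_c^\infty(\R^n)$ that separates Radon measures. Given a rule $a$ and $\mu\in\cR_0$, define the \emph{defect}
\[
\df(a,\mu)=\sum_{j\ge1}2^{-j}\min\bigg\{1,\ \bigg|\frac{\int\zeta_j\,d\omega^\infty}{\int\zeta_0\,d\omega^\infty}-\frac{\int\zeta_j\,d\mu}{\int\zeta_0\,d\mu}\bigg|\bigg\},
\]
where $\omega^\infty$ is associated with $a_\mu$. The defect vanishes exactly when $a_\mu$ is balanced. By Lemma \ref{lm.cont} it is continuous in $\mu$, and $\df(a^t,\mu)$ is jointly continuous in $(t,\mu)$. Since rules commute with homotheties, $\df(a,\sigma_{x,r})$ is given by the same formula with the measures $\sigma$ and $\omega^\infty_{a_\sigma}$ and the functions $\zeta_j((\cdot-x)/r)$.

\subsection{The defect of an $A_\infty$-weight}
A set $\mathcal B\subset\Gamma\times(0,\infty)$ is a \emph{Carleson set} if
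\[
\int_0^R\int_{\Delta(x_0,R)}\mathbf 1_{\mathcal B}(x,r)\,d\sigma(x)\frac{dr}r\le CR^d\qquad\text{for }x_0\in\Gamma,\ R>0.
\]
The next lemma rests on the square function property of $A_\infty$-weights from \cite{fkp,buc}.

\begin{lemma}[$A_\infty$ implies small defect at most scales]\label{lm.defect}
Let $a$ be a rule and $\sigma\in\cR$. If the elliptic measure of $a_\sigma$ is in $A_\infty(\sigma)$, then $\{(x,r):\df(a,\sigma_{x,r})>\eps\}$ is a Carleson set for each $\eps>0$.
\end{lemma}

\begin{proof}
By \ref{E4}, $d\omega^\infty=k\,d\sigma$ for an $A_\infty$-weight $k$. By \cite{hk}, there are finitely many systems of dyadic cubes on $\Gamma$ such that each surface ball lies in a cube of comparable size from one of them. Fix a system, and let $k_Q$ be the $\sigma$-average of $k$ on $Q$. If $Q'$ ranges over the children of $Q$, the ratios $k_{Q'}/k_Q$ are bounded above and have $\sigma$-average $1$. Since $(s-1)^2\lesssim s-1-\log s$ for bounded $s>0$,
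\[
\sum_{Q'}\Big(\frac{k_{Q'}}{k_Q}-1\Big)^2\sigma(Q')\lesssim\sigma(Q)\log k_Q-\sum_{Q'}\sigma(Q')\log k_{Q'}.
\]
We sum over the descendants $Q$ of a cube $Q_0$. The right-hand side telescopes. By Jensen's inequality and the $A_\infty$ condition, the total is at most
\[
\sigma(Q_0)\log k_{Q_0}-\int_{Q_0}\log k\,d\sigma\lesssim\sigma(Q_0).
\]
Given $M'\in\N$ and $\eta>0$, call $Q$ bad if one of these ratios differs from $1$ by more than $\eta$ within $M'$ generations below $Q$. By Chebyshev's inequality, the bad descendants of $Q_0$ satisfy $\sum\sigma(Q)\lesssim_{M',\eta}\sigma(Q_0)$.

Choose $j_0$ with $2^{-j_0}<\eps/2$, and $M$ such that $\zeta_0,\dots,\zeta_{j_0}$ are supported in $B(0,M)$. To each $(x,r)$ we associate a cube $Q\supset\Delta(x,Mr)$ of size comparable to $Mr$. If $Q$ is not bad, then splitting $Q$ into its descendants of generation $M'$ gives
\[
\int\zeta_j\Big(\frac{y-x}r\Big)d\omega^\infty(y)=k_Q\Big[\int\zeta_j\Big(\frac{y-x}r\Big)d\sigma(y)+\theta_jr^d\Big],\qquad 0\le j\le j_0,
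\]
where the $\theta_j$ are as small as we wish if $M'$ is large and then $\eta$ is small. In that case $\df(a,\sigma_{x,r})\le\eps$. The pairs associated with bad cubes form a Carleson set.
\end{proof}

\section{Proof of Theorem \ref{Main1}}\label{S4}

In this section $d$ is an integer, so that $m\ge2$, and $\Gamma$ is uniformly rectifiable. Let $L=-\dv(A\nabla)$, with $A=D^{1-m}\A$, be a natural operator, an operator $L_{s,p}$, or an operator $L^t$. We prove \eqref{eq.cme} for $L$. By Lemma \ref{lm.cme}, this gives Theorem \ref{Main1} and Theorem \ref{Main3}(a). For a matrix field $T$ we write $(\dv T)_i=\sum_j\partial_jT_{ij}$.

\subsection{Step I: Approximation by flat measures}\label{sec.flat}
Set
\[
\dist_{x,r}(\sigma,\nu)=r^{-d-1}\sup\Big\{\Big|\int f\,d(\sigma-\nu)\Big|:\ f\text{ is $1$-Lipschitz},\ \supp f\subset B(x,r)\Big\},
\]
and let $\alpha(x,r)$ be the infimum of $\dist_{x,r}(\sigma,\nu)$ over all flat $\nu$. Tolsa \cite{tol} proved that $\alpha^2\,d\sigma\,dr/r$ is a Carleson measure. Let $s_0=\min\{1,\beta\}$, or $s_0=\min\{1,\beta,s\}$ if $L=L_{s,p}$. Put
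\[
\Theta(x,r)=\sum_{j\ge0}2^{-js_0}\alpha(x,2^jr),\qquad\Theta(X)=\Theta(x,\delta(X)),
\]
where in the second formula $x$ is a point of $\Gamma$ nearest to $X$. The function $\Theta$ is bounded, and $\Theta(x,r)\approx\Theta(x',r')$ if $r\approx r'$ and $|x-x'|\lesssim r$. By Tolsa's theorem and Minkowski's inequality,
\begin{equation}\label{eq.Theta}
\int_{B(x,r)}\Theta^2\delta^{d-n}\lesssim r^d\qquad\text{for }x\in\Gamma,\ r>0.
\end{equation}
Estimates like the next one are used in \cite{dfm2,dem,fen1}.

\begin{lemma}[Potentials are close to flat potentials]\label{lm.alpha}
For each $X\in\Omega$ there is a flat measure $\nu_X$, with density comparable to $1$ and $\dist(X,\supp\nu_X)\approx\delta(X)$, with the following property. If $K$ is smooth on $\R^n\setminus\{0\}$ and homogeneous of degree $-d-s'$, with $s'\ge s_0$, then
\[
|K*\sigma(X)-K*\nu_X(X)|\le C\,\Theta(X)\,\delta(X)^{-s'},
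\]
where $C$ depends only on $K,n,d,s_0,C_0$.
\end{lemma}

\begin{proof}
If $\Theta(X)$ is not small, any $\nu_X$ with the first two properties works. Otherwise, let $x$ be nearest to $X$, let $r_j=2^{j+2}\delta(X)$ and $\alpha_j=\alpha(x,r_j)$, and let $\nu_j$ almost realize $\alpha_j$. Since $\alpha_0$ is small, $\nu_X=\nu_0$ has the first two properties. We claim that
\[
\dist_{x,r_j}(\sigma,\nu_0)\lesssim\alpha_0+\dots+\alpha_j.
\]
This is trivial unless the right-hand side is small. If it is small, then for $i<j$ the densities and directions of $\nu_i$ and $\nu_{i+1}$, and their positions in units of $r_i$, differ by $O(\alpha_i+\alpha_{i+1})$; see \cite[Section 3]{tol}. Hence $\dist_{x,r_j}(\nu_i,\nu_{i+1})\lesssim\alpha_i+\alpha_{i+1}$, and the claim follows. On $\Gamma\cup\supp\nu_0$ we can write $K(X-\cdot)=\sum_jf_j$, where $f_j$ is supported in $B(x,r_j)$ and has Lipschitz constant $O(r_j^{-d-s'-1})$. We apply the claim to each $f_j$ and sum.
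\end{proof}

Let $\nu$ be a flat measure on a plane $P$, and let $X\notin P$. Let $\Pi$ be the orthogonal projection onto the normal space of $P$, let $\tau=\Pi(X-y)$ for $y\in P$, and let $e=\tau/|\tau|$. Then $D_\nu=c|\tau|$, where the constant $c>0$ determines the density of $\nu$. The triples $z=(c,\Pi,e)$ form a manifold $\F$. Since
\[
J_2D_\nu=\big(ce,\ c^2(\Pi-e\otimes e)\big),
\]
we may view $\F$ as a submanifold of the vector space in which $J_2D$ takes its values.

If we build our operator from $\nu$ in place of $\sigma$, then $\A$ becomes a smooth function $\A^\flat(z)$ on $\F$, with elliptic values. Let $z_X\in\F$ correspond to the pair $(\nu_X,X)$. Lemma \ref{lm.alpha}, applied to the derivatives of $|\cdot|^{-d-\beta}$, gives
\begin{equation}\label{eq.jets}
|J_kD(X)-J_kD_{\nu_X}(X)|\le C_k\Theta(X).
\end{equation}
It applies in the same way to the kernels in \eqref{eq.Lsp}. Therefore
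\begin{equation}\label{eq.Aflat}
|\A(X)-\A^\flat(z_X)|\lesssim\Theta(X),\qquad\text{and also}\qquad\delta|\nabla\A|\lesssim1.
\end{equation}
For $L^t$, this paragraph uses our last requirements on the $c_i$. We ask that $c_i$ times the constant in the analogue of \eqref{eq.jets} for $h_i$, and the $C^i$ norm of $c_ih_i$ on $\F\cap\{2^{-i}\le c\le 2^i\}$, be at most $2^{-i}$.

\subsection{Step II: The flat model}
The vector field
\[
V_\mu(X)=\int\frac{X-y}{|X-y|^n}\,d\mu(y)
\]
is divergence free in $\Omega_\mu$, and $|V_\mu|\lesssim w$. For flat $\nu$ it equals $f_0|\tau|^{1-m}e$, where $f_0$ is a fixed positive multiple of $c^{-\beta}$.

\begin{lemma}[The flux of the model Green function]\label{lm.model}
There are a smooth positive function $\gamma$ on $\F$, and smooth functions $\mathcal T$ and $R$ on $\F$ with values in the antisymmetric matrices, such that for each flat $\nu$, outside of $\supp\nu$,
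\begin{equation}\label{eq.model}
D_\nu^{1-m}(\A^\flat)^T\nabla(\gamma D_\nu)=V_\nu+\dv(D_\nu^{2-m}\mathcal T)+R\,\nabla\log D_\nu.
\end{equation}
The matrix $R$ does not depend on $e$, and $R=0$ if $m\ge3$.
\end{lemma}

\begin{proof}
Fix $c$ and $\Pi$. Let $S$ be the unit sphere in the range of $\Pi$; it is connected because $m\ge2$. Put $M=c^{2-m}(\A^\flat)^T$. For a function $\gamma$ on $S$, the left-hand side of \eqref{eq.model} is
\[
|\tau|^{1-m}M(\gamma e+\nabla_S\gamma)=|\tau|^{1-m}(fe+Y+Z),
\]
where $f,Y,Z$ are functions of $e$, with $f$ scalar, $Y$ tangent to $S$, and $\Pi Z=0$. We want $\dv_SY=0$. The map $\gamma\mapsto\dv_SY$ is the adjoint of a second order elliptic operator on $S$ with no term of order zero. By the maximum principle and the Krein-Rutman theorem, its kernel is spanned by one positive function $\gamma$. For this $\gamma$,
\[
\int_Sf=\int_S\big(f+Y\cdot\nabla_S\log\gamma\big)=\int_S\gamma^{-1}M(\gamma e+\nabla_S\gamma)\cdot(\gamma e+\nabla_S\gamma)>0.
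\]
So we can normalize $\gamma$ in such a way that the mean of $f$ is $f_0$. As the kernel always has dimension one, $\gamma$ depends smoothly on $(c,\Pi,e)$.

If $U$ is a vector field that depends only on $\tau$ and is homogeneous of degree $1-m$, then
\[
\dv(U\otimes\tau-\tau\otimes U)=U-\Pi U-\tau\dv U.
\]
Let $\phi$ be the mean zero solution of $-\Delta_S\phi=f-f_0$. For $U=|\tau|^{1-m}(Z+\nabla_S\phi)$, the right-hand side above is $|\tau|^{1-m}((f-f_0)e+Z)$.

It remains to represent $|\tau|^{1-m}Y$. If $m\ge3$, then $S$ carries no harmonic $1$-forms. Hodge theory gives a canonical antisymmetric tangential tensor $B$ with $\dv_SB=Y$, and then $\dv(|\tau|^{2-m}B)=|\tau|^{1-m}Y$. If $m=2$, then $Y$ is a rotation of the circle with constant speed. So $Y=Re$ for a unique antisymmetric $R=\Pi R\Pi$ independent of $e$, and $|\tau|^{-1}Y=R\nabla\log D_\nu$. All these choices are smooth in $(c,\Pi)$.
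\end{proof}

\subsection{Step III: An approximate Green function}
Restrict $\gamma,\mathcal T,R$ to a compact range of $c$ that covers all the measures $\nu_X$. Extend them smoothly to the whole space of values of $J_2D$, keeping $\gamma$ positive and $\mathcal T,R$ antisymmetric. From now on they are evaluated at $J_2D(X)$, where $D=D_\sigma$. Define
\[
\widehat G=\gamma D,\qquad W=V_\sigma+\dv(D^{2-m}\mathcal T).
\]
Then $\widehat G\approx\delta$ and $|W|\lesssim w$. Since $\mathcal T$ is antisymmetric, $\dv W=0$ in $\Omega$. We claim that
\begin{equation}\label{eq.approx}
A^T\nabla\widehat G=W+R\nabla\log D+D^{1-m}E,\qquad\text{with }\ |E|+\delta|\nabla R|\lesssim\Theta.
\end{equation}
Indeed, the equality defines $E$. By the chain rule, $E(X)$ and $D(X)\nabla R(X)$ are smooth functions of the bounded quantities $J_3D(X)$, $D^{m-1}V_\sigma(X)$ and $\A(X)$. By Lemma \ref{lm.model}, both functions vanish at the corresponding quantities for $\nu_X$. The two sets of quantities differ by $O(\Theta(X))$, by Lemma \ref{lm.alpha}, \eqref{eq.jets} and \eqref{eq.Aflat}. This proves \eqref{eq.approx}.

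\subsection{Step IV: The vortex in codimension two}
The term $R\nabla\log D$ is neither small nor divergence free. We handle it by filling in the tubes around $\Gamma$. For each $\ell\in2^\Z$, choose a maximal $\ell$-separated subset $\Gamma_\ell$ of $\Gamma$, and put
\[
U_K(x,\ell)=\{X\in B(x,K\ell):\delta(X)>\ell/K\}.
\]

\begin{lemma}[A bilinear estimate]\label{lm.vortex}
There is $K$ such that, if $B$ is an antisymmetric Lipschitz matrix field with compact support in $\Omega$, and $f$ is locally Lipschitz in $\Omega$, then
\[
\Big|\int B\nabla\log D\cdot\nabla f\Big|\lesssim\sum_\ell\sum_{x\in\Gamma_\ell}\ell^n\sup_{U_K(x,\ell)}|\nabla B|\sup_{U_K(x,\ell)}|\nabla f|.
\]
\end{lemma}

\begin{proof}
Let $\phi_\ell$ be the function $\log(D/2\ell)$, truncated to take values in $[-\log2,0]$. It is Lipschitz on $\R^n$, zero on $\{D\ge2\ell\}$ and constant on $\{D\le\ell\}$, and $\sum_\ell\nabla\phi_\ell=\nabla\log D$ almost everywhere.

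Fix $\ell$. Take a cut-off function $\theta$ equal to $1$ on $\{D\ge\ell\}$ and to $0$ on $\{D\le\ell/2\}$. Take a partition of unity $\{\chi_x\}_{x\in\Gamma_\ell}$ on $\{D\le2\ell\}$, subordinate to the balls $B(x,C\ell)$. All these functions can be chosen $C/\ell$-Lipschitz. Set
\[
f_\ell=\theta f+(1-\theta)\sum_x\chi_xf(X_{x,\ell}),
\]
and define $B_\ell$ from $B$ in the same way. By the Harnack chain condition, if $K$ is large, then $|\nabla f_\ell|\lesssim\sup_{U_K(x,\ell)}|\nabla f|$ on $B(x,C\ell)$, and similarly for $B_\ell$. The matrix $\phi_\ell B_\ell$ is antisymmetric, Lipschitz and compactly supported in $\R^n$, so $\int\dv(\phi_\ell B_\ell)\cdot\nabla f_\ell=0$. Hence
\[
\int B\nabla\phi_\ell\cdot\nabla f=\int B_\ell\nabla\phi_\ell\cdot\nabla f_\ell=-\int_{\{D\le2\ell\}}\phi_\ell\,\dv B_\ell\cdot\nabla f_\ell.
\]
We bound the last integral on each ball $B(x,C\ell)$, and sum over $x$ and $\ell$.
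\end{proof}

\subsection{Step V: Bound on the square function}
Let $Lu=0$ with $|u|\le1$, and fix $x_0\in\Gamma$ and $0<\eta<r$. Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put
\[
\Psi(X)=\chi\Big(\frac{|X-x_0|}r\Big)\Big(1-\chi\Big(\frac{\delta(X)}\eta\Big)\Big),\qquad I=\int|\nabla u|^2\Psi^2\delta w<\infty.
\]
We have $\delta|\nabla\Psi|\lesssim1$ and, by \eqref{eq.w}, $\int|\nabla\Psi|w\lesssim r^d$. Testing the equation with $u\widehat G\Psi^2$ gives
\[
I\lesssim\int A\nabla u\cdot\nabla u\,\widehat G\Psi^2=-\frac12\int\Psi^2A^T\nabla\widehat G\cdot\nabla(u^2)-2\int u\widehat G\Psi\,A\nabla u\cdot\nabla\Psi.
\]
The last term is $O(I^{1/2}r^{d/2})$. In the other one we insert \eqref{eq.approx}. Since $\dv W=0$,
\[
\Big|\int\Psi^2W\cdot\nabla(u^2)\Big|=\Big|\int u^2\,W\cdot\nabla(\Psi^2)\Big|\lesssim r^d.
\]
The term with $E$ is $O(I^{1/2}r^{d/2})$, by the Cauchy-Schwarz inequality and \eqref{eq.Theta}.

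The term with $R$ is present only if $n=d+2$. We apply Lemma \ref{lm.vortex} with $B=\Psi^2R$ and $f=u^2$. Only pairs with $\ell\lesssim r$ and $x\in B(x_0,Cr)$ contribute. For such a pair, write $U=U_K(x,\ell)$ and $U^*=U_{2K}(x,\ell)$, and let $\epsilon_\ell=\ell/r+\mathbf 1_{\{\ell\approx\eta\}}$. Then $\osc_{U^*}\Psi+\ell\sup_{U^*}|\nabla\Psi|\lesssim\epsilon_\ell$. By \eqref{eq.approx} and interior gradient estimates,
\[
\ell\sup_U|\nabla B|\lesssim\Theta(x,\ell)\inf_{U^*}\Psi+\epsilon_\ell,\qquad
\ell\sup_U|\nabla f|\lesssim\min\Big\{1,\Big(\ell^{-d}\int_{U^*}|\nabla u|^2\delta w\Big)^{1/2}\Big\}.
\]
The regions $U^*$ have bounded overlap, and $\ell^n=\ell^d\ell^2$. So the term with $R$ is at most a constant times
\[
\Big(\sum\ell^d\Theta(x,\ell)^2\Big)^{1/2}I^{1/2}+\sum\ell^d\epsilon_\ell\lesssim r^{d/2}I^{1/2}+r^d.
\]
Altogether $I\lesssim r^{d/2}I^{1/2}+r^d$, so that $I\lesssim r^d$. We obtain \eqref{eq.cme} by letting $\eta\to0$.\qed

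\section{Rigidity of balanced operators}\label{S5}

The free boundary results rest on the following statement.

\begin{theorem}[Rigidity]\label{th.rigid}
Let $\mu\in\cR_0$. Each of the following conditions implies that $\mu$ is flat, and in particular that $d$ is an integer.
\begin{enumerate}[(a)]
\item For some $t$, the conductivity $a^t_\mu$ is balanced, and for each $i$ there are arbitrarily small $\eps\ne0$ such that $e^{\eps h_i}a^t_\mu$ is balanced.
\item The set of $t$ for which $a^t_\mu$ is balanced has positive probability.
\item The conductivity $(D_s+D_{s,p})^{1-m}$ is balanced for all $s>0$ and all smooth gauges $p$.
\end{enumerate}
\end{theorem}

\begin{remark}
It is essential that the coefficients may depend on the direction. Let $d$ be an integer, and let $\mu$ be the Hausdorff measure on $\R^{d-1}\times\Z\times S^1\subset\R^{d+2}\subset\R^n$. By uniqueness, every reflection that preserves $\mu$ and $a_\mu$ also preserves $G$. If the rule commutes with isometries, these reflections generate a group that is transitive on $\Gamma$. So all such rules are balanced for $\mu$, although $\mu$ is not flat.
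\end{remark}

In Steps I--III, $a$ is any balanced conductivity for $\mu$, and $G$ and $v_\vp$ are associated with $a$. Constants may depend on $\vp$.

\subsection{Step I: Decay of solutions}

\begin{lemma}\label{lm.decay}
Let $\vp\in C_c^\infty(\R^n)$. For $X\in\Omega$ with $|X|$ large,
\begin{equation}\label{eq.asymp}
v_\vp(X)=b(X)\Big(\int\vp\,d\mu+O(|X|^{-\kappa})\Big),\qquad\text{where }\ b(X)\approx\delta(X)|X|^{-d-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\supp\vp\subset B(0,r_0)$, let $X_0=X_{0,r_0}$, and set $b(X)=\mathcal G(X,X_0)/G(X_0)$. By \ref{E2}, the solution $\mathcal G(X,\cdot)-b(X)G$ is $O(b(X)|X|^{-\kappa})$ in $B(0,2r_0)$. By the boundary Caccioppoli inequality, its gradient obeys the same bound in $L^2(B(0,r_0),w)$. The expansion now follows from \ref{E3} and \eqref{eq.riesz}.

Let $Y$ be a Corkscrew point for $(0,|X|/2K)$. By \ref{E2} and \eqref{eq.Gdelta}, $b(X)\approx\mathcal G(X,Y)/|X|$. Next we compare $\mathcal G(\cdot,Y)$ with $G$ near $X$, using \ref{E2} if $\delta(X)\ll|X|$ and the Harnack inequality otherwise. This gives $\mathcal G(X,Y)\approx(\delta(X)/|X|)\,|X|^{1-d}$.
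\end{proof}

Let $\mathcal Z$ be the set of $\vp\in C_c^\infty(\R^n)$ with $\int\vp\,d\mu=0$. For $\vp\in\mathcal Z$ and large $|X|$, \eqref{eq.asymp} and \eqref{eq.grad} give
\begin{equation}\label{eq.decay}
|v_\vp(X)|+|X|\,|\nabla v_\vp(X)|\lesssim|X|^{-d-\kappa}.
\end{equation}
Since $v_\vp$ has locally finite energy, \eqref{eq.w} shows that $w\nabla v_\vp\in L^1(\R^n)$. Thus
\[
d\vartheta_\vp=a\,\nabla G\cdot\nabla v_\vp\,dX
\]
is a finite signed measure on $\Omega$.

\subsection{Step II: The first variation}
Identity \eqref{eq.aless} below is a variant of Alessandrini's identity from the inverse conductivity problem \cite{ale}.

\begin{lemma}\label{lm.var}
Let $a_j$ be balanced conductivities for $\mu$, with uniform bounds. Suppose that $(a_j-a)/(\eps_ja)$ converges uniformly to a bounded function $h$, where $0\neq\eps_j\to0$. Then $\int h\,d\vartheta_\vp=0$ for all $\vp\in\mathcal Z$.
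\end{lemma}

\begin{proof}
Write $v=v_\vp$ and $\chi_r=\chi(|\cdot|/r)$, with $r$ large. The functions $\chi_rv-\vp$ and $\chi_rG_j$ have compact support and vanish on $\Gamma$. Hence
\[
\int a_j\nabla G_j\cdot\nabla(\chi_rv)=-\int\vp\,d\mu=0\qquad\text{and}\qquad\int a\nabla v\cdot\nabla(\chi_rG_j)=0.
\]
By \eqref{eq.w}, \eqref{eq.Gdelta} and \eqref{eq.decay}, the terms that contain $\nabla\chi_r$ are $O(r^{-\kappa})$. We let $r\to\infty$ and subtract, to get
\begin{equation}\label{eq.aless}
\int(a_j-a)\nabla G_j\cdot\nabla v=0.
\end{equation}
All the Green functions are normalized by $\omega^\infty=\mu$, so Lemma \ref{lm.cont} gives $G_j\to G$. By \eqref{eq.Gdelta}, $\nabla G_j\to\nabla G$ weakly-$*$ in $L^\infty$. On the other hand, $\eps_j^{-1}(a_j-a)\nabla v\to ha\nabla v$ in $L^1$. We divide \eqref{eq.aless} by $\eps_j$ and pass to the limit.
\end{proof}

\subsection{Step III: Averaging over the symmetries}

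\begin{proposition}\label{pr.sym}
Let $H$ be a closed group of homotheties such that $g(\Gamma)=\Gamma$ and $a\circ g=\lambda_g^{1-m}a$ for $g\in H$. Let $\Phi:\Omega\to\R^\N$ be continuous, and assume that
\begin{enumerate}[(1)]
\item $\Phi_\#\vartheta_\vp=0$ for every $\vp\in\mathcal Z$;
\item there is a set $\Omega'\subset\Omega$ of full Lebesgue measure such that any $X,Y\in\Omega'$ with $\Phi(X)=\Phi(Y)$ lie in the same $H$-orbit.
\end{enumerate}
Then $\mu$ is flat.
\end{proposition}

\begin{proof}
For $g\in H$, the function $G\circ g$ is a positive solution that vanishes on $\Gamma$, so it is a multiple of $G$. By applying \eqref{eq.Gdelta} to the iterates of $g$, we see that the factor is $\lambda_g$. With \eqref{eq.riesz}, this gives
\begin{equation}\label{eq.inv}
(\nabla G)\circ g=\nabla G,\qquad g\cdot\mu=\mu.
\end{equation}
We also have $v_\vp\circ g=v_{\vp\circ g}$.

Let $h$ be a bounded continuous $H$-invariant function on $\Omega$. We may assume that $\Omega'$ is a countable union of compact sets. For closed $C\subset\R$, the set $E=\Omega'\cap h^{-1}(C)$ is then also such a union, so $\Phi(E)$ is a Borel set. By (2), $E=\Omega'\cap\Phi^{-1}(\Phi(E))$, and so $\vartheta_\vp(E)=0$ by (1). It follows that
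\begin{equation}\label{eq.orth}
\int h\,d\vartheta_\vp=0\qquad\text{for }\vp\in\mathcal Z.
\end{equation}

Let $dg$ be a left Haar measure on $H$. For $\vp\in\mathcal Z$, set
\begin{equation}\label{eq.avg}
\widetilde v(X)=\int_H\lambda_g^d\,v_\vp(gX)\,dg.
\end{equation}
In each case below where we use it, this integral converges absolutely and locally uniformly in $\Omega$. Then $\widetilde v$ is a solution, and by \eqref{eq.grad} we may differentiate under the integral. We claim that
\begin{equation}\label{eq.product}
G\,\widetilde v\ \text{ is a solution in }\Omega.
\end{equation}
To see this, take $h_0\in C_c(\Omega)$ and put $h(X)=\int_Hh_0(g^{-1}X)\,dg$. The group $H$ acts properly on $\Omega$, because $\lambda_g=\delta(gX)/\delta(X)$. So $h$ is continuous. It is $H$-invariant, and it vanishes on the orbits that miss $\supp h_0$, so it is bounded. By \eqref{eq.orth}, Fubini's theorem, the change of variables $X=gY$ and \eqref{eq.inv},
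\[
0=\int_H\int h_0\,\lambda_g^d\,a\nabla G\cdot\nabla(v_\vp\circ g)\,dY\,dg=\int h_0\,a\nabla G\cdot\nabla\widetilde v.
\]
As $h_0$ is arbitrary, $\nabla G\cdot\nabla\widetilde v=0$. Since $\dv(a\nabla(G\widetilde v))=2a\nabla G\cdot\nabla\widetilde v$, the claim follows.

\smallskip
\noindent\emph{Case 1: $H$ consists of translations.} We view $H$ as a closed subgroup of $\R^n$. Since $0\in\Gamma$, we have $H\subset\Gamma$. So for $r\ge1$ and $X\in\R^n$, the set $H\cap B(X,r)$ is covered by $Cr^d$ unit balls, and its Haar measure is $O(r^d)$. By \eqref{eq.decay}, the integral \eqref{eq.avg} converges locally uniformly on $\R^n$, and $\widetilde v$ is bounded and continuous there.

For large $C$, the function $G(\widetilde v+C)$ is therefore a positive solution. It vanishes on $\Gamma$, its gradient being bounded by \eqref{eq.grad}. By the uniqueness in \ref{E4}, $\widetilde v$ is constant. Its boundary values are $\int_H\vp(x+b)\,db$, so this integral does not depend on $x\in\Gamma$.

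Suppose that there is $x_1\in\Gamma\setminus H$. Take non-negative bump functions $\vp_0$ at $0$ and $\vp_1$ at $x_1$, with equal $\mu$-integrals, such that $\vp_0=0$ on $x_1+H$ and $\vp_1=0$ on $H$. For $\vp=\vp_0-\vp_1$ we get $\widetilde v(0)>0>\widetilde v(x_1)$, a contradiction. Hence $\Gamma=H$, which is a linear image of some $\R^k\times\Z^l$. Ahlfors regularity at small and at large scales gives $k=d=k+l$. So $\Gamma$ is a $d$-plane, and $\mu$ is flat by \eqref{eq.inv}.

\smallskip
\noindent\emph{Case 2: $H$ contains some $g_0$ with ratio $\lambda_0>1$.} The fixed point of $g_0$ lies in $\Gamma$, and after a translation we may assume that it is $0$. The translations in $H$ form a closed subgroup $H_0$ of $\R^n$ with $\lambda_0H_0=H_0$. So $H_0$ is a linear subspace, of some dimension $k$, and $H_0\subset\Gamma$. If $g(X)=\lambda X+b$ is in $H$, then $g_0gg_0^{-1}g^{-1}$ is the translation by $(\lambda_0-1)b$, so $b\in H_0$. Thus
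\[
H=\{X\mapsto\lambda X+b:\ \lambda\in\Lambda,\ b\in H_0\},\qquad dg=\lambda^{-k}\,db\,d^\times\!\lambda,
\]
where $\Lambda$ is a closed subgroup of $(0,\infty)$ with Haar measure $d^\times\!\lambda$.

If $\Gamma=H_0$, then $\mu$ is flat by \eqref{eq.inv}. So suppose that there is $x_1\in\Gamma\setminus H_0$. Then $\Gamma$ contains the distinct parallel $k$-planes $\lambda_0^{-j}x_1+H_0$, $j\ge0$. Since $\mathcal H^d|_\Gamma$ is locally finite, $k<d$.

Take $\psi\in C_c^\infty(\R^n)$ with $\psi\ge0$ and $\int\psi\,d\mu>0$. By \eqref{eq.inv}, the function $\vp=\lambda_0^d\psi(\lambda_0\,\cdot)-\psi$ is in $\mathcal Z$. Let $X'$ denote the component of $X$ orthogonal to $H_0$; it is non-zero for $X\in\Omega$. By \eqref{eq.decay},
\[
\int_{H_0}|v_\vp(X+b)|\,db\lesssim(1+|X'|)^{k-d-\kappa}.
\]
As $k<d$, this shows that \eqref{eq.avg} converges locally uniformly in $\Omega$. By \eqref{eq.asymp}, the function $u(X)=\int_{H_0}v_\psi(X+b)\,db$ is bounded, and $u(X)\approx\delta(X)|X'|^{k-d-1}$ for large $|X'|$. The integral \eqref{eq.avg} now telescopes:
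\begin{align*}
\widetilde v(X)&=\int_\Lambda\Big[(\lambda_0\lambda)^{d-k}u(\lambda_0\lambda X)-\lambda^{d-k}u(\lambda X)\Big]d^\times\!\lambda\\
&=\lim_{j\to\infty}\int_{\Lambda\cap[\lambda_0^j,\lambda_0^{j+1})}\lambda^{d-k}u(\lambda X)\,d^\times\!\lambda\ \approx\ \delta(X)|X'|^{k-d-1}.
\end{align*}
By \eqref{eq.product}, near $x_1$ we have two positive solutions $G\approx\delta$ and $G\widetilde v\approx\delta^2$ that vanish on $\Gamma$. This contradicts \ref{E2}.
\end{proof}

\subsection{Step IV: Proof of Theorem \ref{th.rigid}}

(a) Let $a=a^t_\mu$ and $\Phi=JD$. By Lemma \ref{lm.var}, $\int h_i\,d\vartheta_\vp=0$ for every monomial $h_i$ and every $\vp\in\mathcal Z$. The map $\Phi$ takes values in a product of compact intervals, so $\Phi_\#\vartheta_\vp=0$ by the Stone-Weierstrass theorem.

Let $H$ be the closed group of homotheties $g$ such that $D\circ g=\lambda_gD$ on $\R^n$. They preserve $\Gamma$ and $JD$, so $a\circ g=\lambda_g^{1-m}a$. Suppose that $JD(X)=JD(Y)$, and let $g$ be the homothety with $gX=Y$ and $\lambda_g=D(Y)/D(X)$. Then $D\circ g$ and $\lambda_gD$ have the same Taylor series at $X$. Both are analytic in the complement of $\Gamma\cup g^{-1}(\Gamma)$, which is dense and connected because $d<n-1$. Hence $g\in H$, and Proposition \ref{pr.sym} applies with $\Omega'=\Omega$.

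\smallskip
(b) The set $E$ of these $t$ is closed. A subset of a line has at most countably many isolated points. So by Fubini's theorem, almost every $t\in E$ is, for each $i$, a limit of other points of $E$ that differ from $t$ only in the $i$-th coordinate. Any such $t$ satisfies (a).

\smallskip
(c) For a gauge $p$, let $\rho_p(X)=\min_{y\in\Gamma}p(X-y)$. Let $p$ be smooth. Uniformly for $s\ge1$, we have $D_{s,p}\approx\delta$ and $|\nabla D_{s,p}|\lesssim1$. Since $L^q$ norms converge to the $L^\infty$ norm, $D_{s,p}\to\rho_p$ and $D_s\to\delta$ as $s\to\infty$, locally uniformly. We apply this to the gauges $\eps p$. By Lemma \ref{lm.cont}, $(\delta+\eps\rho_p)^{1-m}$ is balanced for each $\eps>0$, and hence so is $a=\delta^{1-m}$. For this $a$, Lemma \ref{lm.var} gives
\[
\int f_p\,d\vartheta_\vp=0\qquad\text{for }\vp\in\mathcal Z,\qquad\text{where }f_p=\rho_p/\delta.
\]
By uniform approximation this holds for all gauges, smooth or not.

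Now $\min\{f_p,f_{p'}\}=f_{\min\{p,p'\}}$, and $f_p\equiv\lambda$ when $p=\lambda|\cdot|$. So $\int\min\{f_p,\lambda\}\,d\vartheta_\vp=0$ for all $\lambda>0$, and the right derivative at $\lambda=1$ gives $\vartheta_\vp(\{f_p>1\})=0$. The family of sets $\{f_p>1\}$ is closed under finite intersections, contains $\Omega$, and generates the same $\sigma$-algebra as the functions $f_p$. Therefore $\Phi_\#\vartheta_\vp=0$ for $\Phi=(f_{p_1},f_{p_2},\dots)$, where the gauges $p_j$ are dense among all gauges for the uniform norm on $S^{n-1}$.

Let $H$ be the group of all homotheties that preserve $\Gamma$. It remains to check hypothesis (2) of Proposition \ref{pr.sym}. For $X\in\Omega$, put
\[
\Gamma_X=\frac{X-\Gamma}{\delta(X)},\qquad r_X(e)=\inf\{r>0:re\in\Gamma_X\}\in[1,\infty]\quad\text{for }e\in S^{n-1}.
\]
The function $r_X$ is lower semicontinuous, and $f_p(X)\ge1$ if and only if $1/p\le r_X$ on $S^{n-1}$. Hence $\Phi(X)$ determines $r_X$. In other words, it determines the part of $\Gamma_X$ that is visible from the origin.

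A given $y\in\Gamma$ can be hidden from $X$ only if $X=y+\lambda(y'-y)$ with $y'\in\Gamma$ and $\lambda>1$. These $X$ form a set of dimension at most $d+1<n$. So there is a set $\Omega'$ of full measure from whose points all elements of a fixed countable dense subset of $\Gamma$ are visible. For $X\in\Omega'$, the set $\Gamma_X$ is the closure of its visible part. Thus, if $X,Y\in\Omega'$ and $\Phi(X)=\Phi(Y)$, then $\Gamma_X=\Gamma_Y$. This says that the homothety with ratio $\delta(Y)/\delta(X)$ that maps $X$ to $Y$ is in $H$.\qed

\section{Proofs of Theorems \ref{Main2} and \ref{Main3}}\label{S6}

Suppose first that $d$ is an integer. For $\mu\in\cR_0$, let
\[
b\beta(\mu)=\inf_P\Big(\sup_{y\in\Gamma\cap B(0,1)}\dist(y,P)+\sup_{y\in P\cap B(0,1)}\dist(y,\Gamma)\Big),
\]
where $P$ ranges over the $d$-planes. We use the bilateral weak geometric lemma of David and Semmes \cite[Theorem I.2.4 and Chapter II.2]{ds2}: there is $\eps_0=\eps_0(n,d,C_0)>0$ such that $\Gamma_\sigma$ is uniformly rectifiable as soon as $\{(x,r):b\beta(\sigma_{x,r})>\eps_0\}$ is a Carleson set. Let $\mathcal K$ be the closure of $\{\mu\in\cR_0:b\beta(\mu)>\eps_0\}$. If $d$ is not an integer, let $\mathcal K=\cR_0$.

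In both cases $\mathcal K$ is compact and contains no flat measure. Since $\Gamma\times(0,\infty)$ is not a Carleson set, we have:
\begin{equation}\label{eq.bwgl}
\begin{gathered}
\text{if }\{(x,r):\sigma_{x,r}\in\mathcal K\}\text{ is a Carleson set,}\\
\text{then $d$ is an integer and $\Gamma$ is uniformly rectifiable.}
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem \ref{Main2}]
Let $\mathcal Q$ be the set of polynomials $q$ with $|q(JD_\mu)|\le\eps$ for all $\mu\in\cR$, and let $a_q$ be the rule $e^{q(JD)}D^{1-m}$. By Theorem \ref{th.rigid}(a) with $t=0$, the open sets $\{\mu:\df(a_q,\mu)>0\}$, $q\in\mathcal Q$, cover $\mathcal K$. So there are $q_1,\dots,q_N\in\mathcal Q$ and $\eta>0$ such that
\[
\max_l\df(a_{q_l},\mu)>\eta\qquad\text{for }\mu\in\mathcal K.
\]
If (iii) holds with these polynomials, then by Lemma \ref{lm.defect} the set $\{(x,r):\sigma_{x,r}\in\mathcal K\}$ lies in a union of $N$ Carleson sets, and \eqref{eq.bwgl} gives (i). The same argument with Theorem \ref{th.rigid}(c) shows that (iv) implies (i). Finally, (i) implies (ii) and (iv) by Theorem \ref{Main1}, and (ii) contains (iii).
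\end{proof}

\begin{proof}[Proof of Theorem \ref{Main3}]
Part (a) was proved in Section \ref{S4}.

(b) Let $C_j(t)\in[0,\infty]$ be the best Carleson constant of the set
\[
\mathcal B_j(t)=\{(x,r):\df(a^t,\sigma_{x,r})>1/j\}.
\]
By Fatou's lemma it is lower semicontinuous in $t$. By Lemma \ref{lm.defect}, the Borel set $S$ where all the $C_j$ are finite contains every $t$ with $\omega_{L^t}\in A_\infty(\sigma)$. Suppose that $\PP(S)>0$. If the numbers $M_j$ grow fast enough, then $E=\{t:C_j(t)\le M_j\text{ for all }j\}$ has positive probability. The function
\[
f(\mu)=\int_E\df(a^t,\mu)\,d\PP(t)
\]
is continuous on $\cR_0$, and it is positive on $\mathcal K$ by Theorem \ref{th.rigid}(b). Choose $j$ with $f>2/j$ on $\mathcal K$. As the defect is at most $1$,
\[
\mathbf 1_{\mathcal K}(\sigma_{x,r})\le j\int_E\mathbf 1_{\mathcal B_j(t)}(x,r)\,d\PP(t).
\]
So $\{(x,r):\sigma_{x,r}\in\mathcal K\}$ is a Carleson set with constant $jM_j$. By \eqref{eq.bwgl}, we are in case (a).

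(c) Consider the Borel sets
\[
\mathcal Y=\Big\{(t,x):\lim_{r\to0}\df(a^t,\sigma_{x,r})=0\Big\},\qquad\Gamma'=\big\{x\in\Gamma:\PP(\{t:(t,x)\in\mathcal Y\})>0\big\}.
\]
Let $x\in\Gamma'$, and let $\mu$ be a limit of measures $\sigma_{x,r_j}$ with $r_j\to0$. Then $\df(a^t,\mu)=0$ whenever $(t,x)\in\mathcal Y$, so $\mu$ is flat by Theorem \ref{th.rigid}(b). If $d\notin\N$, this shows that $\Gamma'$ is empty. If $d\in\N$, we use the Marstrand-Mattila criterion \cite[Theorem 16.7]{mat}: a measure that has, almost everywhere, positive lower density, finite upper density and only flat tangent measures is rectifiable. It applies to $\sigma|_{\Gamma'}$, which has almost everywhere the same densities and tangent measures as $\sigma$.

Let $k_t$ be the density of the absolutely continuous part of $\omega^\infty_{L^t}$. By the differentiation theorem, for $\sigma$-almost every $x$ we have
\[
|\omega^\infty_{L^t}-k_t(x)\sigma|(B(x,r))=o(r^d)\qquad\text{as }r\to0.
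\]
If also $k_t(x)>0$, this implies that $(t,x)\in\mathcal Y$. By Fubini's theorem, for almost every $t$ the set of $x\notin\Gamma'$ with $(t,x)\in\mathcal Y$ is $\sigma$-null. For these $t$, we conclude that $k_t=0$ almost everywhere outside $\Gamma'$. This proves (c), because $\omega^X_{L^t}$ and $\omega^\infty_{L^t}$ have the same null sets by \ref{E4}.
\end{proof}

\end{document}
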